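\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ov}{\overline}

\begin{document}

\title[Normal and commensurated subgroups of AHA groups]{Normal and commensurated subgroups of asymptotically hereditarily aspherical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F67, 20F69, 20J05, 57M07}
\keywords{systolic group, asymptotic asphericity, normal subgroup, commensurated subgroup, finiteness properties}

\begin{abstract}
We show that a finitely presented commensurated subgroup of an asymptotically hereditarily aspherical (AHA) group is virtually free or of finite index. A finitely presented AHA group with an infinite finitely presented normal subgroup of infinite index is virtually free-by-free. This extends Osajda's normal subgroup theorem for SimpHAtic groups, with no assumption on dimension or hyperbolicity.

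We also show that the homological version of that theorem is false: a hyperbolic systolic group can map onto $\bZ$ with a kernel which is of type $FP$ but is not virtually free. In particular, hyperbolic groups can have subgroups of type $FP$ that are not finitely presented. This answers a question of R.~Kropholler.
\end{abstract}

\maketitle

\section{Introduction}

\emph{Systolic complexes} \cite{Che,JS1} are simplicial analogues of nonpositively curved spaces. Groups acting on them geometrically can have any dimension, yet they contain no essential spheres at large scales. Januszkiewicz and \'Swi\k{a}tkowski \cite{JS2} made this precise by the notion of \emph{asymptotic hereditary asphericity} (AHA). Between the systolic groups and the AHA groups lie the \emph{SimpHAtic} groups. These act geometrically on simply connected flag complexes all of whose full subcomplexes are aspherical; see \cite{Osa,OS}.

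Bieri \cite{Bie} proved that in a finitely generated group of cohomological dimension two, finitely presented normal subgroups of infinite index are free. Osajda \cite[Theorem 1 and Corollary 2]{Osa} proved that such subgroups are virtually free in SimpHAtic groups, and in AHA groups of finite virtual cohomological dimension. For infinite subgroups of hyperbolic groups in these two classes, he showed that the quotient is virtually free as well \cite[Corollaries 3 and 4]{Osa}. Our first result removes the assumptions of finite dimension and hyperbolicity, and weakens normality. Recall that $K<G$ is \emph{commensurated} if all its conjugates are commensurable with it.

\begin{theorem}\label{t:1}
Let $K$ be a finitely presented commensurated subgroup of infinite index in a finitely generated AHA group $G$.
\begin{enumerate}
\item The group $K$ is virtually free.
\item If $K$ is infinite and $G$ is finitely presented, then $G$ is the fundamental group of a finite graph of groups whose vertex and edge groups are commensurable with $K$.
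\item If, in addition, $K$ is normal, then $G/K$ is virtually free, and $G$ is virtually a semidirect product of two finitely generated free groups.
\end{enumerate}
\end{theorem}

Baumslag--Solitar groups and products of two free groups are AHA \cite{OS}, so the situations in (2) and (3) do occur. Splittings as in (2) were obtained by Margolis \cite{Mar} for groups of type $VFP$ with $\operatorname{vcd}G=\operatorname{vcd}K+1$. Here no relation between the dimensions is assumed.

The argument for (1) applies to arbitrary finitely presented subgroups.

\begin{theorem}\label{t:2}
Let $H_1,H_2$ be finitely presented subgroups of a finitely presented AHA group. Then $H_1\cap gH_2g^{-1}$ is locally virtually free for all $g$ outside finitely many double cosets $H_1xH_2$.
\end{theorem}

\begin{corollary}\label{c:1}
Let $H$ be a finitely presented subgroup of a finitely presented AHA group $G$.
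\begin{enumerate}
\item[(a)] Either $H$ is virtually free, or it has finite index in its commensurator.
\item[(b)] If $H$ is subnormal, then it is virtually free or of finite index.
\item[(c)] If $H$ is commensurated and $\operatorname{cd}_{\bQ}G\geqslant3$, then $H$ is finite or of finite index.
\end{enumerate}
\end{corollary}

One hypothesis remains. Bieri's argument is homological, and it needs only that the normal subgroup has type $FP_2$. One would like to have the same for SimpHAtic groups. Our last result shows that this fails even for hyperbolic systolic groups, and even for subgroups of type $FP$ over $\bZ$.

\begin{theorem}\label{t:3}
There is an exact sequence $K\rightarrowtail G\twoheadrightarrow\bZ$ such that:
\begin{enumerate}
\item $G$ is a torsion-free hyperbolic systolic group of cohomological dimension three, and has index eight in a right-angled Coxeter group;
\item $K$ acts freely and cocompactly on an acyclic $2$--complex, and hence has type $FP$;
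\item $K$ is neither virtually free nor finitely presented.
\end{enumerate}
\end{theorem}

The first groups of type $FP$ that are not finitely presented are due to Bestvina and Brady \cite{BB}. R.~Kropholler \cite{Kro} found subgroups of hyperbolic groups that have type $FP_2$ and are not finitely presented. His subgroups do not have type $FP_3$, and he asked whether there are examples of type $FP_n$ for $2<n\leqslant\infty$ \cite[Question 1]{Kro}. Theorem~\ref{t:3} answers this for all $n$. We know of no earlier answer, even for $n=3$. Other algebraic fibrations of hyperbolic Coxeter groups, with finitely generated or finitely presented kernels, are constructed in \cite{JNW,LMSSW,IMN}.

\subsection*{Ideas of the proofs}
In \cite{Osa}, group cohomology is used to find an essential sphere of some dimension at infinity, and this is where finite dimension is needed. We use only $2$--spheres, each made of two distant discs and an annulus. In an AHA space, filling such a sphere shows that the core of the annulus bounds a chain close to the annulus. A graph in which all loops bound close to themselves is a quasi-tree. This gives Theorems~\ref{t:1} and~\ref{t:2}.

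For Theorem~\ref{t:3} we use Bestvina--Brady Morse theory, with the Morse functions of Jankiewicz--Norin--Wise \cite{JNW}. We need a finite $6$--large $2$--complex with eight prescribed acyclic subcomplexes. We start from a graph containing many almost disjoint copies of a fixed graph $\Gamma$, in the spirit of the Ruzsa--Szemer\'edi construction \cite{RS}. We kill its homology with acyclic blocks in place of discs, as in Kan--Thurston constructions \cite{KT}. The blocks introduce new edges, and hence new cycles. We kill these by coning off randomly chosen copies of $\Gamma$, each together with one new edge. This last step does not enlarge the graph, so the process ends.

\subsection*{Article's structure}
Section~\ref{s:prel} contains definitions and two lemmas. Theorem~\ref{t:2} is proved in Section~\ref{s:t2}, and Theorem~\ref{t:1} and Corollary~\ref{c:1} in Section~\ref{s:t1}. Section~\ref{s:t3} contains the construction for Theorem~\ref{t:3}.

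\section{Preliminaries}\label{s:prel}

Homology has integer coefficients unless stated otherwise. Finitely generated groups carry left-invariant word metrics.

\subsection{Asymptotic hereditary asphericity}
For a subset $U$ of a metric space $X$, the simplices of the \emph{Rips complex} $P_r(U)$ are the finite subsets of $U$ of diameter at most $r$. The space $X$ is \emph{AHA} if for every $r$ there is $R=R(r)\geqslant r$ such that, for all $U\subseteq X$ and $i\geqslant2$, every map $S^i\to P_r(U)$ is null-homotopic in $P_R(U)$. For a finitely generated group this does not depend on the generating set \cite{JS2}.

\begin{lemma}\label{l:sphere}
Let $U,U_1,U_2$ be subsets of an AHA space, with $d(U_1,U_2)>R=R(r)$. Let $\gamma_1,\gamma_2$ be freely homotopic edge loops in $P_r(U)$. Suppose that $\gamma_i$ lies in $P_r(U_i)$ and is null-homotopic there, for $i=1,2$. Then $\gamma_1$ is null-homologous in $P_R(U)$.
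\end{lemma}

\begin{proof}
The three homotopies form a sphere in $P_r(U_1\cup U\cup U_2)$. Its homology class is represented by a simplicial cycle $c_1+c+c_2$, with $c_i$ in $P_r(U_i)$, $c$ in $P_r(U)$, and $\partial c_1=\gamma_1$. By AHA, this cycle is the boundary of a chain $b_1+b_2$ in $P_R(U_1\cup U\cup U_2)$, where $b_1$ collects the simplices meeting $U_1$. The chain
\[
c_1-\partial b_1=\partial b_2-c-c_2
\]
has boundary $\gamma_1$. Let $\sigma$ be a simplex in its support. If $\sigma$ meets $U_1$, then the right side shows that $\sigma$ occurs in $c$. Otherwise, the left side shows that $\sigma$ is a face of a simplex of $b_1$, so $\sigma$ misses $U_2$ as well. In both cases $\sigma\subseteq U$.
\end{proof}

\subsection{Quasi-trees}
A \emph{quasi-tree} is a connected graph quasi-isometric to a tree. A finitely generated group whose Cayley graph is a quasi-tree is virtually free. More generally, suppose that a totally disconnected locally compact group acts vertex-transitively on a locally finite quasi-tree, with compact open stabilizers. Then it is the fundamental group of a finite graph of compact open subgroups \cite[Theorem 3.28]{KM}.

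\begin{lemma}\label{l:qt}
Let $C$ be a connected graph and let $r\geqslant1$. If every edge loop $c$ in $C$ is null-homologous in $P_r(c^{(0)})$, then $C$ is a quasi-tree.
\end{lemma}

\begin{proof}
Let $v_0,\ldots,v_k$ be a geodesic and let $m<k$. By Manning's bottleneck criterion \cite[Theorem 4.6]{Man}, it suffices to show that every path from $v_k$ to $v_0$ comes within $2r$ of $v_m$. Suppose that some path does not, and let $c$ be the loop it forms with the geodesic. Define a $1$--cochain on $P_r(c^{(0)})$ with value $1$ on the oriented edges $v_iv_j$ with $i\leqslant m<j$, and vanishing off these edges. A simplex containing such an edge lies within $2r$ of $v_m$, so all its vertices are on the geodesic. Hence the cochain is a cocycle. Its value on $c$ is $1$, a contradiction.
\end{proof}

\subsection{Large complexes and Coxeter groups}\label{s:cox}
A simplicial complex is \emph{$6$--large} if it is flag and every cycle of length $4$ or $5$ in it has a chord. It is \emph{systolic} if it is simply connected and has $6$--large links. A complex with $6$--large links and no essential loops of length less than $6$ is $6$--large \cite[Corollary 1.5]{JS1}.

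Let $L$ be a finite $6$--large complex, and let $W_L$ be the right-angled Coxeter group with nerve $L$. It acts geometrically on its Davis complex, a CAT(0) cube complex with vertex set $W_L$ and vertex links $L$. It is hyperbolic, by the no-square criterion of Gromov and Moussong; see \cite{Dav}. Replacing each cube by the simplex on its vertices gives a systolic complex \cite[Section 3]{Ocox}. So $W_L$ and its finite index subgroups are systolic.

\section{Proof of Theorem~\ref{t:2}}\label{s:t2}

If $d(H_1,gH_2)\leqslant R$, then $H_1gH_2$ meets the ball of radius $R$ about $1$. Theorem~\ref{t:2} is therefore the case $\pi=\mathrm{id}$ of the following.

\begin{prop}\label{p:far}
Let $\pi\colon\widehat G\to G$ be a homomorphism from a finitely presented group to a finitely generated AHA group. Let $H_1,H_2<\widehat G$ be finitely presented, with $\pi$ injective on $H_1$. There is $R$ such that, whenever $d(\pi(H_1),\pi(gH_2))>R$, every finitely generated subgroup $N$ of $H_1\cap gH_2g^{-1}$ is virtually free.
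\end{prop}

\begin{proof}
Choose finite presentations of $H_1,H_2,\widehat G$ such that the generators of $\widehat G$ include those of $H_1$ and $H_2$. We may assume that $\pi$ is $1$--Lipschitz. Let $r\geqslant 1$ bound the lengths of all the relators, and put $R=R(r)$.

Fix $g$ and $N$, and a word $\omega$ representing $g$. For each generator $s$ of $N$, choose a word $\alpha_s$ for $s$ in the generators of $H_1$, and a word $\beta_s$ for $g^{-1}sg$ in the generators of $H_2$. Choose a van Kampen diagram over $\widehat G$ for $\alpha_s\omega\beta_s^{-1}\omega^{-1}$.

Let $c$ be a loop in the Cayley graph of $N$. The words $\alpha_s$ turn it into a loop $\gamma_1$ in $H_1$. The words $\beta_s$ give a loop $\gamma_2$ in $gH_2$ through the points $xg$, $x\in c^{(0)}$. The loops $\pi\gamma_1$ and $\pi\gamma_2$ are null-homotopic in $P_r(\pi(H_1))$ and $P_r(\pi(gH_2))$, respectively. Translates of the chosen diagrams give a homotopy between them in $P_r(U)$, where $U$ is the $\rho$--neighborhood of $\pi(c^{(0)})$ and $\rho$ does not depend on $c$. By Lemma~\ref{l:sphere}, $\pi\gamma_1$ bounds in $P_R(U)$.

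Send each point of $U$ to a vertex of $c$ whose image is nearest to it. Since $\pi$ is injective on $N$ and balls in $G$ are finite, this defines a simplicial map $P_R(U)\to P_{r'}(c^{(0)})$, where we use the metric of $N$ and $r'$ does not depend on $c$. After a uniform increase of $r'$, each subpath $\alpha_s$ is sent into a simplex, so $\pi\gamma_1$ is sent to a loop homotopic to $c$. Now Lemma~\ref{l:qt} applies.
\end{proof}

\section{Proofs of Theorem~\ref{t:1} and Corollary~\ref{c:1}}\label{s:t1}

\begin{proof}[Proof of Theorem~\ref{t:1}]
Fix a finite symmetric generating set of $G$ containing one of $K$.

(1) Let $\widehat G$ be the multiple HNN extension of $K$ with one stable letter for each generator $s$, conjugating $K\cap s^{-1}Ks$ as $s$ does. It is finitely presented, it commensurates $K$, and there is an epimorphism $\pi\colon\widehat G\to G$ which is the identity on $K$. Each double coset of $K$ in $G$ is a finite union of cosets, so there are infinitely many double cosets. Hence Proposition~\ref{p:far}, with $H_1=H_2=K$, applies to some $g\in\widehat G$. The finite index subgroup $K\cap gKg^{-1}$ of $K$ is then virtually free.

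(2) Let $Q$ be the graph on $G/K$ in which distinct cosets $gK$ and $gsK$ are adjacent, for $g\in G$ and generators $s$. It is connected and locally finite, and $G\to Q$ is $1$--Lipschitz. Choose $r$ so that every loop of the Cayley graph is null-homotopic in $P_r(G)$, and so that, for each generator $s$, those with vertices in $K\cup sK$ are null-homotopic in $P_r(K\cup sK)$. The latter is possible because $sK$ lies in a bounded neighborhood of $K$, and $K$ is finitely presented.

Let $c$ be a loop in $Q$, and let $U\subseteq G$ be the union of the cosets on $c$. Lift $c$ to a loop $\gamma$ in $U$, inserting paths within cosets. It is null-homotopic in $P_r(U_1)$ for some finite set $U_1$. A finite index subgroup of $K$ fixes every vertex of $c$. This subgroup is infinite, so it contains $k$ with $d(U_1,kU_1)>R=R(r)$.

Join each vertex $x$ of $\gamma$ to $kx$ by a path in $xK=kxK$. Each edge of $\gamma$, its translate by $k$, and two of these paths form a loop in a translate of some $K\cup sK$. Thus $\gamma$ and $k\gamma$ are homotopic in $P_r(U)$. By Lemma~\ref{l:sphere}, $\gamma$ bounds in $P_R(U)$, and hence $c$ bounds in $P_R(c^{(0)})$. By Lemma~\ref{l:qt}, $Q$ is a quasi-tree.

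By \cite[Theorem 3.28]{KM}, the closure of the image of $G$ in $\operatorname{Aut}(Q)$ acts on a tree, with finite quotient and compact open stabilizers. By density, $G$ has the same orbits. All compact open subgroups are commensurable, so the stabilizers in $G$ are commensurable with $K$.

(3) Now $Q$ is a Cayley graph of $G/K$, so this group has a free subgroup $F$ of finite index. The preimage of $F$ is $K\rtimes F$. It contains $K_0\rtimes F$ with finite index, where $K_0$ is a characteristic free subgroup of finite index in $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:1}]
Suppose that $H$ is not virtually free. By Theorem~\ref{t:2}, its commensurator consists of finitely many double cosets, and each of them is a finite union of cosets. This proves (a). Part (b) follows by induction along a subnormal series. If $H$ is commensurated, infinite and of infinite index, then $G$ acts on a tree with virtually free stabilizers, by Theorem~\ref{t:1}. Then $\operatorname{cd}_{\bQ}G\leqslant2$, which proves (c).
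\end{proof}

\section{Proof of Theorem~\ref{t:3}}\label{s:t3}

\subsection{Reduction to a finite complex}
A \emph{signed graph} is a finite bipartite graph $\Lambda$, with \emph{parts} $V_1,V_2$, in which each vertex has a sign. The \emph{kind} of a vertex is its part together with its sign. For $\eta\in\{\pm\}^2$, the \emph{piece} $\Lambda^\eta$ is the subgraph induced on $V_1^{\eta_1}\cup V_2^{\eta_2}$.

A \emph{coned graph} $L$ is obtained from $\Lambda$ by adding cones over subgraphs $\Lambda_z$. Their \emph{apexes} $z$ form a third part $V_3$, and also have signs. For $\eps=(\eta,\eps_3)\in\{\pm\}^3$, the \emph{piece} $L^\eps$ is the full subcomplex on $\Lambda^\eta\cup V_3^{\eps_3}$. We use two elementary facts.
\begin{enumerate}
\item[(F1)] If $\Lambda$ and all $\Lambda_z$ are nonempty and connected, then $L$ is acyclic exactly when $\bigoplus_zH_1(\Lambda_z)\to H_1(\Lambda)$ is an isomorphism.
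\item[(F2)] If $L$ is $6$--large, then $\Lambda$ has girth at least $6$, and a cycle of length at most $5$ with exactly one apex $z$ lies in the cone over $\Lambda_z$.
\end{enumerate}
The second holds because every chord of such a cycle must end at $z$.

\begin{prop}\label{p:L}
There is a $6$--large coned graph $L$ with $H_2(L)\neq0$ whose eight pieces are acyclic.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:3}, assuming Proposition~\ref{p:L}]
Let $\chi\colon W_L\to\{\pm\}^3$ send each generator in $V_i$ to the change of the $i$--th sign, and put $G=\ker\chi$. This group acts freely and cocompactly on the Davis complex $X$. By Subsection~\ref{s:cox}, it is torsion-free, hyperbolic and systolic. The complex $G\backslash X$ has one $3$--cube for each triangle of $L$, and two squares for each edge of $L$. A nonzero $2$--cycle in $L$ gives a $3$--cycle with the same coefficients. Hence $H_3(G;\bQ)\neq0$ and $\operatorname{cd}G=3$.

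As in \cite{JNW}, for $v\in V_i$ direct the edge $\{w,wv\}$ away from $w$ if $v$ has sign $\chi_i(w)$. This is consistent and $G$--invariant, and opposite edges of a square get the same direction. So there is a function $h\colon X\to\mathbb R$, affine on cubes and increasing by $1$ along directed edges, with $h(1)=0$. Its restriction to $G$ is a homomorphism to $\bZ$. It is nontrivial, since $h(v^+v^-)=2$ for $v^\pm\in V_1^\pm$. Let $K$ be its kernel.

The ascending and descending links at $w$ are $L^{\chi(w)}$ and $L^{-\chi(w)}$. They are acyclic, so the inclusion of a level set of $h$ into $X$ is a homology isomorphism \cite[Corollary 2.6]{BB}. The level set is a $2$--complex on which $K$ acts freely and cocompactly. This proves (2). If $K$ were virtually free, then $H_3(G;\bQ)$ would vanish. So it is not, and by Theorem~\ref{t:1} it is not finitely presented.
\end{proof}

The rest of the section proves Proposition~\ref{p:L}.

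\subsection{Arboreal graphs}
Call a signed graph \emph{arboreal} if its four pieces are trees. Given a map $S$ from the vertices of a graph to $\{0,1\}^J\subset\bZ^J$, call a pair of vertices $(b,b')$ \emph{rigid} if $S(v)-S(u)=S(b')-S(b)$ only for $(u,v)=(b,b')$.

\begin{lemma}\label{l:gamma}
For all $k,\ell\geqslant1$ there are an arboreal graph $\Gamma$ without $4$--cycles, a finite set $J$, and an injection $S\colon\Gamma^{(0)}\to\{0,1\}^J$ such that:
\begin{enumerate}
\item two vertices are adjacent exactly when their Hamming distance is $1$;
\item given at most $k$ vertices, there is a vertex of any prescribed kind which is at Hamming distance at least $\ell$ from all of them, and forms a rigid pair with each of them that lies in the other part.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $m=(4k+1)\ell$, and let $\Pi$ be the complete $5$--partite graph with classes of size $a=16m$. A cyclic order of the classes gives a \emph{pentagonal signing} of the edges of $\Pi$: edges between consecutive classes are positive, and the others are negative. The opposite of a pentagonal signing is pentagonal.

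\emph{Fibers.} Fix a pentagonal signing. View each triangle with exactly two positive edges as joining these two edges. The triangles whose positive edges meet at a given vertex of $\Pi$ form a copy of $K_{a,a}$, which contains two edge-disjoint Hamiltonian cycles. The positive subgraph of $\Pi$ is connected, so we obtain two disjoint sets of triangles, each connecting all the positive edges. Reduce them to spanning trees. Give the triangles of one tree the sign $+$, and those of the other the sign $-$. Do the same for the negative edges. The \emph{fiber} is the incidence graph between the edges of $\Pi$, forming $V_1$, and the chosen triangles, forming $V_2$. Each of its pieces is a subdivided spanning tree with some leaves added. So the fiber is arboreal.

\emph{Connectors.} Let $T$ be the tree with vertices $y_0$ and $y_i,y_i',\tau_i$, $1\leqslant i\leqslant m$, in which $\tau_i$ is adjacent to $y_{i-1},y_i,y_i'$. Take two pentagonal signings that are neither equal nor opposite. Assign them alternately to the $y_i$, and assign to $y_i'$ the opposite of the signing at $y_i$. Over each of these vertices $y$ place the corresponding fiber, with vertices written $(s,y)$.

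For each $i$ and each $(\alpha,\alpha',\delta)\in\{\pm\}^3$, choose an edge $s$ of $\Pi$ with sign $\alpha$ at $y_{i-1}$ and sign $\alpha'$ at $y_i$. Choose these $8m$ edges pairwise disjoint. Add a \emph{connector} $(s,\tau_i)\in V_2^\delta$, adjacent to $(s,y_{i-1})$, $(s,y_i)$ and $(s,y_i')$. This defines $\Gamma$. In the piece $(\alpha,\delta)$, one connector over $\tau_i$ joins the fibers over $y_{i-1}$ and $y_i$, one joins those over $y_{i-1}$ and $y_i'$, and two are leaves. So $\Gamma$ is arboreal.

Let $J$ consist of the vertices of $\Pi$ and the edges of $T$. Let $S(s,y)$ be the indicator function of the vertices of $s$ and the edges of the path $[y_0,y]$. Then (1) is immediate. A $4$--cycle would be a square of the cube $\{0,1\}^J$. It cannot have both directions in $\Pi$, since always $|s|\in\{2,3\}$. It cannot have both in $T$, since $T$ is a tree. It cannot have one in each, since connectors are not adjacent.

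For (2), take one candidate for each $i\in\{\ell,2\ell,\ldots,m\}$: a connector $(s,\tau_i)$ or its neighbor $(s,y_{i-1})$, of the prescribed kind. For a given vertex $(s',y')$, at most one candidate lies over a point of $T$ closer than $\ell$ to $y'$, and at most three have $s\cap s'\neq\emptyset$. So some candidate has neither defect for any of the given vertices. The difference between $S$ of this candidate and $S(s',y')$ determines both $T$--coordinates. Any other pair with the same difference therefore arises by adding the same nonempty set to $s$ and to $s'$. This is impossible if one of the two vertices is a triangle or a connector.
\end{proof}

\subsection{Acyclic blocks}

\begin{lemma}\label{l:block}
Let $m\geqslant6$ be even and let $\eps=(\eta,\eps_3)$. There are coned graphs $D\subset\widehat D$ with the same apexes, and an $m$--cycle $c\subset D$ containing no apex, such that:
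\begin{enumerate}
\item $D=D^\eps$ is acyclic, and the link $F_z$ of each apex $z$ in $D$ is connected;
\item the piece $\eta$ of the link of $z$ in $\widehat D$ collapses onto $F_z$, and the other three pieces are trees;
\item $\widehat D$ is $6$--large;
\item if a path of length $j\leqslant5$ in $\widehat D$ has its ends on $c$ and no edge in $c$, then its ends are at distance at most $j/2$ in $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take two vertices $o_1,o_2$, and edges $x_i$ from $o_1$ to $o_2$, for $i\in\bZ/16m$. For each $i\neq0$ attach a $2$--cell along
\[
x_i\,x_{i+1}^{-1}\,x_{i+3}\,x_{i+7}^{-1}\,x_{i+15}\,x_{i+3}^{-1}\,x_{i+7}\,x_{i+15}^{-1}.
\]
Its cellular boundary is $x_i-x_{i+1}$, so the resulting complex $D_0$ is acyclic. Attach one more cell along the word $x_0x_{16}^{-1}x_{32}\cdots x_{16(m-1)}^{-1}$. The indices of the edges meeting at corners at $o_1$ differ by $2,8,4,15$ or $16$. At $o_2$ they differ by $1,4,12,8$ or $16$. No pair occurs twice at the same vertex, so both links are simple graphs.

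Cone off every $2$--cell from a center. Give $o_1,o_2$ and the centers the types $1,2,3$. Subdivide each triangle into $\nu^2$ triangles in the standard way, where $\nu\equiv1\pmod3$ is large. Put the vertex with barycentric coordinates $(a_1,a_2,a_3)/\nu$ in the part $a_1+2a_2+3a_3\bmod3$, and assign signs according to $\eps$. We obtain a coned graph whose apexes have connected links. All its vertex links have girth at least $6$, and it has no short essential loops, so it is $6$--large. Let $c$ be the link of the center of the last cell, and let $D$ be the complement of the open star of this center. Then $D$ is $6$--large and deformation retracts onto $D_0$.

Near $c$, the complex $D$ consists of $m$ flat sectors. Its vertices lie in layers, the $i$--th layer crossing each sector in $i$ edges, and $c$ is the first layer. Radial projection onto $c$ sends an edge whose outer end is in the $i$--th layer to a segment of length at most $1/i$. This proves (4) for $D$.

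For each apex $z$ take a new arboreal graph $\Gamma_z$ from Lemma~\ref{l:gamma}. Join each vertex of $F_z$ to a vertex of $\Gamma_z$ which lies in the other part and outside $\Gamma_z^\eta$. Join one vertex of $F_z$ also to a vertex of $\Gamma_z^\eta$ in the other part. By Lemma~\ref{l:gamma}(2), we may choose these vertices of $\Gamma_z$ at pairwise distances at least $4$. Extend the cone with apex $z$ over $\Gamma_z$ and the joining edges. This defines $\widehat D$, and (2) holds.

The complex $\widehat D$ is flag. A chordless cycle of length $4$ or $5$ through a vertex of $\Gamma_z$ cannot contain $z$, since $z$ is adjacent to that vertex and to all its other neighbors. So the cycle lies in $\Gamma_z$ or uses two joining edges, and both are impossible. This proves (3). Finally, a subpath through $\Gamma_z$ can be replaced by one through $z$ which is no longer, so (4) persists.
\end{proof}

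Fix such a \emph{block} $\widehat D$ for each $\eps$ and each even $m$ with $6\leqslant m\leqslant20$. Let $k$ bound their numbers of vertices. Fix $\Gamma,J,S$ from Lemma~\ref{l:gamma} for this $k$ and for $\ell=1500$, and write $B=\Gamma^{(0)}$. Below, $n$ is a sufficiently large integer, and implied constants do not depend on it.

\subsection{The main graph}
Choose primes $q\in[n^2,2n^2]$ and $p\in[n^{200},2n^{200}]$. Put $A=\bZ/p$, and regard $J$ as a subset of $\bF_q$. A \emph{letter} is an element of $J\times\bF_q\times\{1,\ldots,n\}$, and its first coordinate is its \emph{class}. There are $O(n^3)$ letters. A \emph{word} $w=(w_j)_{j\in J}$ is a choice of one letter of each class. The \emph{pool} of an affine function $\alpha\colon\bF_q\to\bF_q$ consists of the words in which each $w_j$ has second coordinate $\alpha(j)$. Words from different pools share at most one letter. They share none if the two functions differ by a constant.

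A \emph{form} is a formal integer combination of letters. The \emph{norm} of a form or a chain is the sum of the absolute values of its coefficients. For $d\in\bZ^J$ we write $w(d)=\sum_jd_jw_j$.

\begin{lemma}\label{l:t}
There is a homomorphism $t$ from forms to $A$ such that:
\begin{enumerate}
\item $t(\varphi)\neq0$ for every nonzero form $\varphi$ of norm at most $60$;
\item if $d\in\{0,\pm1\}^J$ has exactly $500$ nonzero entries, and $w$ is a uniformly random word from any one pool, then $t(w(d))$ takes each value with probability between $\frac1{2p}$ and $\frac3{2p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the values on letters independently and uniformly. Then (1) fails with probability $O(n^{180}/p)$. Fix a pool and $d$, and let $\mu_j$ be the distribution of $t(w_j)$. By Fourier inversion, (2) holds if
\[
\sum_{\psi\neq1}\ \prod_{d_j\neq0}|\widehat\mu_j(\psi)|\leqslant\tfrac12,
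\]
where $\psi$ runs over the characters of $A$. The factors are independent and $\mathbb E|\widehat\mu_j(\psi)|^2=1/n$, so the sum has expectation at most $pn^{-250}$. There are $O(n^4)$ choices of the pool and of $d$. By Markov's inequality, (2) fails with probability $O(n^{-46})$.
\end{proof}

The \emph{main graph} $\Omega$ has vertex set $B\times A$, with kinds inherited from $B$. Whenever $S(v)-S(u)$ is the $j$--th basis vector and $\lambda$ is a letter of class $j$, join $(u,a)$ to $(v,a+t(\lambda))$, for all $a\in A$. This oriented edge has the \emph{label} $\lambda$, and its reverse has the label $-\lambda$. For a word $w$ and $a\in A$, the vertices $(u,a+t(w(S(u))))$, $u\in B$, carry a copy $\Gamma(w,a)$ of $\Gamma$. These copies are the components of the subgraph formed by the edges with letters in $w$. We note:
\begin{equation}\label{e:labels}
\text{in a reduced path of length at most $3$ in $\Omega$, no two labels are opposite.}
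\end{equation}
Indeed, consecutive opposite labels mean backtracking. Suppose that the first and third labels are opposite. The middle one has another class, since the signs within one class alternate along a path. Then Lemma~\ref{l:gamma}(1) gives a $4$--cycle in $\Gamma$, a contradiction. By \eqref{e:labels} and Lemma~\ref{l:t}(1), the graph $\Omega$ is simple and has girth at least $6$.

\subsection{Killing the homology of the main graph}
Let $I$ be the smallest set of positive integers which contains $p$ and the representatives in $[1,p]$ of all $t(\lambda)$, and which contains $\lfloor i/2\rfloor$ and $\lceil i/2\rceil$ together with each $i\geqslant2$. Then $|I|=O(n^3\log n)$.

For each of the eight $\eps=(\eta,\eps_3)$ we attach new paths, called \emph{arcs}, to $\Omega^\eta$. Each has length $6$ or $7$, as parity requires, and has its vertices in the piece $\eta$. Fix a vertex $b_0$ of $\Gamma^\eta$. For every $a\in A$ attach:
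\begin{itemize}
\item an arc $\sigma_b$ from $(b_0,a)$ to $(b,a)$, for each vertex $b\neq b_0$ of $\Gamma^\eta$;
\item an arc $u_i$ from $(b_0,a)$ to $(b_0,a+i)$, for each $i\in I$.
\end{itemize}
Let $\sigma_{b_0}$ be the trivial path. At each $(b_0,a)$ we have the following cyclically reduced closed paths, of even lengths between $6$ and $20$:
\[
u_{\lfloor i/2\rfloor}u_{\lceil i/2\rceil}u_i^{-1}\quad(2\leqslant i\in I),\qquad
\sigma_bf\sigma_{b'}^{-1}u_{t(\lambda)}^{-1},\qquad u_p.
\]
Here $f$ runs over the edges of $\Omega^\eta$ from $(b,a)$ to $(b',a+t(\lambda))$ with label $\lambda$. Along each of these paths attach a block $\widehat D$ for $\eps$, by its cycle $c$. Let $\Theta$ be the union of $\Omega$ and all the arcs. It has girth at least $6$. Let $Y$ be the union of $\Theta$ and all the blocks. By Lemma~\ref{l:block}(4), the link of an apex meets $c$ in at most an edge, and $Y$ is a simplicial coned graph.

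Let $Y_\eps\subset Y$ consist of $\Omega^\eta$, the arcs for $\eps$, and the subcomplexes $D$ of the blocks for $\eps$, except that we use \emph{only one} of the $p$ blocks attached along the paths $u_p$. Then $Y_\eps$ is acyclic. To see this, replace each $D$ by a disc, which does not change the homology. The discs of the second family collapse through the edges $f$. Those of the first family then collapse through the arcs $u_i$, in decreasing order of $i$. There remain the arcs $\sigma_b$ and $u_1$. They form a connected graph with one cycle, and the disc along $u_p$ kills this cycle.

The group $A$ acts freely on $Y$, and the quotient $\ov Y$ has $M=O(n^3\log n)$ cells. Vertices and edges of $\Omega$ are called \emph{main}. The other vertices and edges of the signed graph underlying $Y$ are called \emph{auxiliary}. We use the same terms in $\ov Y$, whose set of main vertices is $B$.

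A $1$--chain in $\ov Y$ is \emph{balanced} if it has no main edges and its boundary is supported on $B$. An \emph{excursion} is a path in $\ov Y$ without main edges which becomes an embedded cycle when $B$ is identified to a point. Every balanced chain is a sum of excursions, without cancellation.

\begin{lemma}\label{l:Y}
\begin{enumerate}
\item The complex $Y$ is $6$--large.
\item An excursion of length at most $5$ lifts to a path in $Y$ which is closed, or whose ends are joined by a main edge. In particular, every excursion of length at most $4$ contains an apex.
\item For each auxiliary edge $e$, at most one main edge lies together with $e$ in the link of an apex.
\item There is a kind-preserving map $\beta$ from the main and auxiliary vertices of $\ov Y$ to $B$, equal to the identity on $B$, and injective on the link of each apex of $Y$. It sends the ends of each auxiliary edge to a rigid pair at Hamming distance at least $\ell$.
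\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{crossing} is a path in a block with its ends on $c$ and otherwise disjoint from $c$. It has length at least $2$. If its length is at most $5$, then Lemma~\ref{l:block}(4) provides a \emph{shortcut} in $c$ of at most half that length.

(1) Consider a cycle of length at most $5$. It is not contained in $\Theta$. If it misses $\Theta$, it lies in a block. If it has two crossings, then each has length at most $3$, and its shortcut is a chord. If it has one crossing, then the rest of the cycle equals the shortcut, since $\Theta$ has girth at least $6$. So the cycle comes from a block, and Lemma~\ref{l:block}(3) applies.

(2) The group $A$ permutes the blocks freely, so an excursion missing $\Theta/A$ lifts to a closed path. Otherwise replace its crossings by shortcuts. If a shortcut uses a main edge, then the crossing either is the whole excursion or has length at least $4$. Each block has at most one main edge, so the new path in $\Theta/A$ uses at most one. It is too short to traverse an arc, so it reduces to a point or to that edge. The last assertion follows from (1) and (F2).

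(3) A link containing a main edge meets $c$ only in that edge. So $e$ is not in $\Theta$, and $e$ determines the block.

(4) Define $\beta$ one vertex at a time by Lemma~\ref{l:gamma}(2). Treat the arcs first, applying the lemma to the values already given to the neighbors along the arc. Then treat the blocks, applying it to all values already given in the same block.
\end{proof}

\subsection{Absorbing the auxiliary vertices}
Identify the vertices of $Y$ equivariantly with $\ov Y^{(0)}\times A$, extending the given identification on $\Omega$. Choose $\xi(y)\in A$ for each auxiliary vertex $y$ of $\ov Y$, and identify $(y,a)$ with $(\beta(y),a+\xi(y))$. No edges or triangles are identified. Call the result $L_0$, and its underlying signed graph $\Lambda$. The vertex set of $\Lambda$ is $B\times A$.

The quotients $L_0/A$ and $\ov Y$ have the same edges, and we regard their $1$--chains as chains in $\ov Y$. The \emph{value} of an ordered pair of vertices of $L_0$ is the second $A$--coordinate minus the first. This defines the value of an oriented edge, and by linearity the value $\val(\gamma)$ of a $1$--chain. If $\gamma$ has norm at most $5$ and $\partial\gamma$ involves an auxiliary vertex, then $\val(\gamma)$ is uniformly distributed for random $\xi$. Since $M^5n^{180}=o(p)$, we can fix $\xi$ so that the following holds.
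\begin{enumerate}
\item[$(*)$] If $\val(\gamma)+t(\varphi)=0$, for a chain $\gamma$ of norm at most $5$ and a form $\varphi$ of norm at most $60$, then $\partial\gamma$ involves no auxiliary vertex.
\end{enumerate}

\begin{lemma}\label{l:L0}
The complex $L_0$ is simplicial and $6$--large.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:Y}(1), it suffices to show that every cycle $C$ of length $2,\ldots,5$ in $L_0$ is the image of a cycle in $Y$. Let $\ov C$ be its projection to $L_0/A$. No two edges of $\ov C$ cancel: they would be consecutive, which means backtracking, or separated by a single edge, which would be a loop. By $(*)$, $\ov C$ is a $1$--cycle in $\ov Y$. It has value $0$, so we need only show that its consecutive edges are consecutive in $\ov Y$. This can fail only at a vertex $\beta(y)$ which $\ov C$ visits more than once, where $y$ is an auxiliary vertex of the chain $\ov C$.

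Let $\tau$ be an excursion of this chain through $y$. By Lemma~\ref{l:Y}(2), a lift of $\tau$, closed up by a main edge if necessary, is a cycle $Z$ in $Y$. It has length at most $5$, because $\tau$ is closed if it has five edges. Thus $Z$ contains an apex, and $\tau$ has at least three edges. Any two vertices of $Z$ other than apexes are adjacent or lie in the link of one apex. This follows from (F2) if $Z$ has one apex, and is evident if it has two. So $\beta$ is injective on these vertices, and $\tau$ visits $\beta(y)$ only once.

At most two edges of $\ov C$ remain. If $\tau$ is closed, then none remain, since they would form a cycle of value $0$ and lift to a double edge of $Y$. Otherwise they join the ends of $\tau$, which lie in different parts. So they form one edge, or a path through an apex. In each case $\ov C$ visits $\beta(y)$ only once.
\end{proof}

\subsection{Routing the auxiliary edges}
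Orient each auxiliary edge $e$ of $\Lambda/A$ from its end $b\in V_1$ to its end $b'\in V_2$, and put $d_e=S(b')-S(b)$. Assign two pools to $e$, one for each sign, so that:
\begin{itemize}
\item all the assigned pools are distinct;
\item the two affine functions for $e$ differ by $1$;
\item neither pool uses the letter of the main edge associated with $e$ in Lemma~\ref{l:Y}(3), if there is one.
\end{itemize}
A greedy choice works: there are $q^2\geqslant n^4$ pools, and at each step only $O(M+q)$ of them are excluded.

In each pool assigned to $e$ choose a word $w$ with
\begin{equation}\label{e:route}
t(w(d_e))=\val(e).
\end{equation}
Such words exist by Lemma~\ref{l:t}(2). Both ends of any lift $\tilde e$ of $e$ then lie in one graph $\Gamma(w,a)$. Add a cone over $\Lambda_z=\Gamma(w,a)\cup\tilde e$, and give its apex $z$ the sign of the pool. We call $z$ a \emph{routing apex} of $\tilde e$. Let $L_1$ be the union of $L_0$ and all these cones. Its underlying graph is still $\Lambda$.

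\begin{lemma}\label{l:L1}
The words can be chosen so that $L_1$ is $6$--large.
\end{lemma}

\begin{proof}
A \emph{diagonal} of an apex $z$ is an ordered pair of distinct vertices of $\Lambda_z$ which are not adjacent in $\Lambda_z$. We arrange the following, for every diagonal $(x,y)$ of a routing apex $z$.
\begin{enumerate}
\item[(R1)] Every embedded path of length at most $3$ in $\Lambda$ from $x$ to $y$ lies in $\Lambda_z$.
\item[(R2)] If $(x,y')$ is a diagonal of an apex $z'\neq z$, then $y$ and $y'$ are distinct and not adjacent.
\end{enumerate}
This suffices. By (R1) and Lemma~\ref{l:L0}, $L_1$ is flag, and a chordless cycle of length $4$ or $5$ must contain a routing apex. Such a cycle contradicts (R1) if it has one apex, and (R2) if it has two. Note that distinct translates of $\Lambda_z$ are disjoint, so in (R2) the apexes lie in different orbits.

Let $e$ and $w$ be the edge of $\Lambda/A$ and the word defining $z$. Let $(x,y)$ lie over $(u,v)\in B^2$, and put $d=S(v)-S(u)$. For $\kappa\in\{0,\pm1\}$, the value of $(x,y)$ is
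\[
t(w(d))=\kappa\val(e)+t(\varphi),\qquad\text{where }\varphi=w(d-\kappa d_e).
\]
Call the diagonal \emph{short} if $\varphi$ involves at most $12$ letters for some $\kappa$, and \emph{long} otherwise. This does not depend on $w$.

\medskip\noindent
\emph{Long diagonals.} Choose the words independently, each uniformly among the solutions of \eqref{e:route} in its pool. We claim that a long diagonal takes any given value with probability at most $3n^{-13}$. Since $d_e$ has at least $1500$ nonzero entries, there are $\kappa$ and a set $J_0$ of $500$ of these positions on which $d-\kappa d_e$ vanishes. By Lemma~\ref{l:t}(2), conditioning on \eqref{e:route} multiplies the probability of any event about $(w_j)_{j\notin J_0}$ by at most $3$. The form $\varphi$ involves at least $13$ letters, all of classes outside $J_0$. Fix all but $13$ of them. By Lemma~\ref{l:t}(1), the $n^{13}$ choices of the rest give distinct values. This proves the claim.

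There are $O(M)$ orbits of diagonals. If (R1) or (R2) fails and a long diagonal is involved, then its value is one of $O(M^3)$ elements determined by $L_0$ and the other words. The total probability is $O(M^4n^{-13})=o(1)$. Fix words for which no such failure occurs.

\medskip\noindent
\emph{Short diagonals.} Now let $(x,y)$ be short, with corresponding $\kappa$ and $\varphi$. Then $\varphi$ has norm at most $24$. By Lemma~\ref{l:gamma}(1) and the rigidity of the ends of $e$:
\begin{equation}\label{e:phi}
\text{$\varphi\neq0$, and $\varphi$ involves at least two letters if $\kappa=0$.}
\end{equation}
In each case below we equate two values. By $(*)$, the non-main edges in the equation form a balanced chain. Once these are eliminated, Lemma~\ref{l:t}(1) turns the equation into an equality of forms.

\emph{Case 1: a path $\pi$ as in (R1).} The chain $\kappa e$ minus the auxiliary part of $\pi$ is balanced. It has norm at most $4$ and no apex, so it is zero by Lemma~\ref{l:Y}(2). No edges of $\pi$ cancel in $\Lambda/A$, since the first and third run in the same direction between the parts. So $\pi$ has no auxiliary edge if $\kappa=0$, and exactly one, over $e$, otherwise. Hence $\varphi$ is the sum of the labels of $\pi$. No two of these labels are opposite. This follows from \eqref{e:labels}, unless they lie on the two sides of the auxiliary edge, and then it follows from $\varphi\neq0$. So all the letters of $\pi$ belong to $w$. At each of its vertices, $\Lambda_z$ contains all the edges with letters in $w$ and all the edges over $e$. Thus $\pi\subseteq\Lambda_z$.

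In the remaining cases suppose that (R2) fails. Let $g$ be the orbit of the edge from $y$ to $y'$, or $0$ if $y=y'$. Let $\lambda(g)$ be its label if it is a main edge, and $0$ otherwise.

\emph{Case 2: $z'$ is a routing apex.} Its diagonal is short as well, with data $e',\kappa',\varphi'$. As in Case 1, the auxiliary part of $\kappa e+g-\kappa'e'$ is zero, and
\[
\varphi'-\varphi=\lambda(g).
\]
Suppose that $g$ is not auxiliary. Then either $\kappa=\kappa'=0$ and the two words share at most one letter, or $e=e'$ and they share none. By \eqref{e:phi}, the left side involves at least two letters, a contradiction. Suppose that $g$ is auxiliary. Then exactly one of $\kappa,\kappa'$ is zero, and $\varphi=\varphi'$. By \eqref{e:phi}, the words share two letters, again a contradiction.

\emph{Case 3: $z'$ is an apex of $Y$.} The non-main part of $\kappa e+g-(xz'y')$ is balanced and has norm at most $4$. Let $\tau$ be its excursion through $z'$. Since $(x,y')$ is a diagonal, Lemma~\ref{l:Y}(2) shows that $\tau$ has at least three edges. A single edge is not an excursion, so $\tau$ is the whole chain. Close up a lift of $\tau$ by a main edge $f$, putting $f=0$ if it is already closed. By (F2), the resulting cycle lies in the cone with apex $z'$. We obtain
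\[
\varphi+\lambda(g)=\lambda(f).
\]
If $\kappa=0$, then $g$ is the third edge of $\tau$, so $\varphi=\lambda(f)$, contrary to \eqref{e:phi}. If $\kappa\neq0$, then a lift of $e$ lies in the link of $z'$. By the choice of pools, the letter of $f$, if any, does not occur in $\varphi$. If $g$ is not main, this contradicts $\varphi=\lambda(f)$ and $\varphi\neq0$. If $g$ is main, then $\tau$ has three edges, and $f\neq0$ because $(x,y')$ is a diagonal. Then $\lambda(g)=\lambda(f)$, so $\varphi=0$, a contradiction.
\end{proof}

\subsection{Selecting the apexes}

\begin{proof}[Proof of Proposition~\ref{p:L}]
For $\eps=(\eta,\eps_3)$, let $\Delta_\eps$ be the signed graph underlying $Y_\eps$. It is connected, since $Y_\eps$ and the links $F_z$ are. Choose a forest $\Phi_\eps\subset\Delta_\eps$ which contains all its vertices and has exactly one main vertex in each component. Let $E_\eps$ consist of the edges of $\Phi_\eps$ and the edges of $\Lambda^\eta$ not belonging to $\Delta_\eps$. All these edges are auxiliary.

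Let $L$ be the full subcomplex of $L_1$ spanned by $\Lambda$ and by the following apexes, for all $\eps$: those of $Y_\eps$, and the routing apex of sign $\eps_3$ of each edge in $E_\eps$. By Lemma~\ref{l:L1}, $L$ is $6$--large.

Fix $\eps$. The graph $\Lambda^\eta$ is connected, since the image of $\Delta_\eps$ contains all its vertices. An apex selected for $(\eta',\eps_3)$, with $\eta'\neq\eta$, has a tree as its link in $L^\eps$. An apex $z$ of $Y_\eps$ has a link collapsing onto $F_z$, and $\bigoplus_zH_1(F_z)=H_1(\Delta_\eps)$ by (F1). The routing apex of $e\in E_\eps$ has as its link a tree of main edges together with $e$. Let $\zeta_e$ be the cycle in this link. By (F1), it remains to show that
\[
H_1(\Lambda^\eta)=H_1(\Delta_\eps)\oplus\bigoplus_{e\in E_\eps}\bZ\zeta_e.
\]

Take a $1$--cycle in $\Lambda^\eta$ and view it as a $1$--chain in $Y$. There is a unique combination of the $\zeta_e$, $e\notin\Delta_\eps$, whose subtraction leaves a chain in $\Delta_\eps$. Since $\Phi_\eps$ is a forest rooted at the main vertices, there is then a unique combination of the $\zeta_e$, $e\in\Phi_\eps$, whose subtraction makes the boundary vanish at all auxiliary vertices. The remaining boundary is supported on main vertices and vanishes in $\Lambda$, so it is zero. This proves the decomposition, and $L^\eps$ is acyclic.

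Finally, the graph $\Lambda^{(+,+)}$ contains a nonzero $1$--cycle. It bounds both in $L^{(+,+,+)}$ and in $L^{(+,+,-)}$. These pieces have no common triangle, so the difference of the two fillings is a nonzero element of $H_2(L)$.
\end{proof}

\begin{thebibliography}{LMSSW}

\bibitem[BB]{BB} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997), 445--470.

\bibitem[Bie]{Bie} R.~Bieri, \emph{Normal subgroups in duality groups and in groups of cohomological dimension 2}, J. Pure Appl. Algebra 7 (1976), 35--51.

\bibitem[Che]{Che} V.~Chepoi, \emph{Graphs of some CAT(0) complexes}, Adv. in Appl. Math. 24 (2000), 125--179.

\bibitem[Dav]{Dav} M.~W.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[IMN]{IMN} G.~Italiano, M.~Migliorini and A.~Ng, \emph{Improved algebraic fibrations of high-dimensional hyperbolic groups}, arXiv:2606.05091.

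\bibitem[JNW]{JNW} K.~Jankiewicz, S.~Norin and D.~T.~Wise, \emph{Virtually fibering right-angled Coxeter groups}, arXiv:1711.11505.

\bibitem[J\'S1]{JS1} T.~Januszkiewicz and J.~\'Swi\k{a}tkowski, \emph{Simplicial nonpositive curvature}, Publ. Math. Inst. Hautes \'Etudes Sci. 104 (2006), 1--85.

\bibitem[J\'S2]{JS2} T.~Januszkiewicz and J.~\'Swi\k{a}tkowski, \emph{Filling invariants of systolic complexes and groups}, Geom. Topol. 11 (2007), 727--758.

\bibitem[KT]{KT} D.~M.~Kan and W.~P.~Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology 15 (1976), 253--258.

\bibitem[KM]{KM} B.~Kr\"on and R.~G.~M\"oller, \emph{Analogues of Cayley graphs for topological groups}, Math. Z. 258 (2008), 637--675.

\bibitem[Kro]{Kro} R.~Kropholler, \emph{Hyperbolic groups with almost finitely presented subgroups}, with an appendix by R.~Kropholler and F.~Vigolo, arXiv:1809.10594.

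\bibitem[LMSSW]{LMSSW} J.-F.~Lafont, B.~Minemyer, G.~Sorcar, M.~Stover and J.~Wells, \emph{High dimensional hyperbolic Coxeter groups that virtually fiber}, arXiv:2502.12906.

\bibitem[Man]{Man} J.~F.~Manning, \emph{Geometry of pseudocharacters}, Geom. Topol. 9 (2005), 1147--1185.

\bibitem[Mar]{Mar} A.~Margolis, \emph{Groups of cohomological codimension one}, arXiv preprint, 2019.

\bibitem[Osa1]{Ocox} D.~Osajda, \emph{A construction of hyperbolic Coxeter groups}, Comment. Math. Helv. 88 (2013), 353--367; arXiv:1003.0774.

\bibitem[Osa2]{Osa} D.~Osajda, \emph{Normal subgroups of SimpHAtic groups}, arXiv:1501.00951.

\bibitem[O\'S]{OS} D.~Osajda and J.~\'Swi\k{a}tkowski, \emph{On asymptotically hereditarily aspherical groups}, Proc. Lond. Math. Soc. 111 (2015), 93--126.

\bibitem[RS]{RS} I.~Z.~Ruzsa and E.~Szemer\'edi, \emph{Triple systems with no six points carrying three triangles}, Colloq. Math. Soc. J\'anos Bolyai 18 (1978), 939--945.

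\end{thebibliography}

\end{document}
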